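# Singular ℚ-homology planes with smooth locus of general type are Gorenstein, with one exception

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a singular $\mathbb Q$-homology plane whose smooth locus is of log general type. Palka and Koras proved that $\bar\kappa(S)\ge0$. We prove that $\bar\kappa(S)=2$. More precisely, the singular point of $S$ is Du Val unless $S$ is one explicit surface, which has a point of type $\frac13(1,1)$. A related construction gives a counterexample to Palka's Negativity Conjecture.

## 1. Results

We work over $\mathbb C$. A *$\mathbb Q$-homology plane* is a normal surface $S$ with $H^*(S,\mathbb Q)=\mathbb Q$. We write $S_0$ for its smooth locus and $\bar\kappa(S)$ for the logarithmic Kodaira dimension of a resolution, so that $\bar\kappa(S)\le\bar\kappa(S_0)$.

Suppose that $S$ is singular and $\bar\kappa(S_0)=2$. To my knowledge, the best previous results are the following (see also [Pa2, §12]).

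- $S$ has exactly one singular point, and it is a quotient singularity [Pa1, Prop. 1.3].
- $\bar\kappa(S)\ge0$. This is the theorem of Palka and Koras [PK], whose proof is computer-assisted. The contractible case is due to Koras and Russell [KR].
- If $S$ is $\mathbb Z$-acyclic, the singular point is cyclic (Gurjar, Koras, Miyanishi and Russell [GKMR, Thm. 1]).

Let $\omega=e^{2\pi i/3}$ and $\mathcal E=\mathbb C/\mathbb Z[\omega]$. Put
$$\mathcal U=\{(u,v)\in\mathcal E^2:\ u\ne0,\ v\ne0,\ u\ne v\},\qquad S^*=\mathcal U/\langle (u,v)\mapsto(\omega v,\omega u)\rangle .$$

**Theorem A.** *Let $S$ be a singular $\mathbb Q$-homology plane with $\bar\kappa(S_0)=2$.*

1. *Either the singular point of $S$ is Du Val, or $S\cong S^*$. The surface $S^*$ does occur, and its singular point has type $\frac13(1,1)$.*
2. *$\bar\kappa(S)=2$.*
3. *If $S$ is $\mathbb Z$-acyclic, its singular point has type $A_n$.*

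Part 2 weakens the hypothesis $\bar\kappa(S)=-\infty$ of the Palka–Koras theorem to $\bar\kappa(S)\le1$, which is optimal. Our proof uses neither their theorem nor a computer.

The next result is independent of Theorem A.

**Theorem B.** *There is a smooth $\mathbb Q$-homology plane with a simple normal crossing (snc) completion $(V,D)$ such that $K_V+\frac12D$ is big and $K_V\cdot(K_V+D)=1$.*

This disproves the Negativity Conjecture $\kappa(K_V+\frac12D)=-\infty$ [Pe, Conj. 1.2]. Since $\chi(T_V(-\log D))=K_V\cdot(K_V+D)$, it also disproves the unobstructedness part of the Flenner–Zaidenberg conjecture ([FZ], [Pe, Conj. 1.1(b)]).

**Method.** The surface $S_0$ carries a multivalued volume form, which defines a flat logarithmic connection on the canonical bundle. If the singular point is not Du Val, the de Rham complex of this connection has nonzero first cohomology. This forces a fibration on the canonical cover, which we then classify.

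The use of logarithmic de Rham complexes follows Deligne and Esnault–Viehweg [EV]. The device of deleting a boundary component and applying the Bogomolov–Miyaoka–Yau inequality comes from [KR, PK, GKMR]. The surface $\mathcal U$ is a relative of Hirzebruch's examples [Hi].

## 2. Quoted results

We write $e(\cdot)$ for the topological Euler characteristic. Let $S$ be as in Theorem A, let $q$ be its singular point, and let $g$ be the order of the local fundamental group at $q$. Let $(V,\Gamma)$ be the snc-minimal completion of $S_0$. Write $\Gamma=D+E$, where $E$ is the exceptional divisor over $q$, and put $K=K_V$. Note that $e(S_0)=0$.

**(F1)** $S$ is affine and rational, and contains no topologically contractible curve. The divisors $D$ and $E$ are trees of smooth rational curves, and their components form a basis of $\operatorname{Pic}V\otimes\mathbb Q$. The negative part of the Zariski decomposition of $K+\Gamma$ is the bark of $\Gamma$. If $q$ is not Du Val, its coefficients lie in $[0,1)$. See [Pa1], [GPS], [GM] and [PK, Prop. 3.1(i),(ii),(v),(vi)]. These statements do not use any hypothesis on $\bar\kappa(S)$.

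**(F2)** If $(X,\Delta)$ is a projective dlt surface pair with $\Delta$ reduced and $K_X+\Delta$ nef, then $(K_X+\Delta)^2\le3e_{\rm orb}(X\setminus\Delta)$. Here a point with local fundamental group $G_x$ counts as $1/|G_x|$ [La].

**(F3)** A smooth quasi-projective surface with $\bar\kappa=-\infty$ is dominated by images of $\mathbb A^1$ [KMc, Thm. 1.1].

**(F4)** Let a line bundle on $V$ carry a flat connection with logarithmic poles along $\Gamma$, and let $\mathbb L$ be its local system. Let $D^-$ be the union of the components where the residue is a positive integer, and put $U=V\setminus(\Gamma-D^-)$. Then the logarithmic de Rham complex has hypercohomology $H^*(U,D^-\cap U;\mathbb L)$.

This is Deligne's comparison; see [EV]. Locally the complex is a product of one-variable complexes $x^n\mapsto(n+a)x^n\,dx/x$. These compute $j_!$ if $a$ is a positive integer and $Rj_*$ otherwise.

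**(F5)** An irregular minimal surface of general type satisfies $K^2\ge2p_g\ge2h^{1,0}$ [De].

**(F6)** The Milnor fibre of a smoothing of a reduced curve germ is connected. It is a disc only if the germ is smooth, and an annulus only if the germ is a node [BG].

Other standard theorems are named where they are used.

## 3. The exceptional surface

The automorphism $\tau(u,v)=(\omega v,\omega u)$ has order 6, and $\tau^3$ acts freely on $\mathcal U$. Let $0,\pm p$ be the fixed points of $\omega$ on $\mathcal E$. The scalar $\tau^2$ has exactly two fixed points on $\mathcal U$, namely $(p,-p)$ and $(-p,p)$, and they form one orbit. So $S^*$ has one singular point, of type $\frac13(1,1)$.

Since $e(\mathcal U)=2$, we have $e(S^*)=1$. The three deleted curves are numerically independent, and their sum $\Theta$ is ample with $\Theta^2=6$. Hence $\mathcal U$ is affine and $H^1(\mathcal U,\mathbb Q)=H^1(\mathcal E^2,\mathbb Q)$, which has no invariants. Therefore $S^*$ is $\mathbb Q$-acyclic.

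Blow up the origin and the two fixed points, with exceptional curves $R_0,R_1,R_2$. The boundary becomes snc, and the log canonical divisor is $\Theta-R_0+R_1+R_2$. The quotient by $\tau$ is a log canonical completion of the minimal resolution of $S^*$.

Outside the boundary, the quotient map ramifies only along $R_1$ and $R_2$, with index 3. So the log canonical divisor of the quotient pulls back to $\Theta-R_0-R_1-R_2$. This divisor has square 3 and meets $\Theta$ positively, so it is big. Thus $\bar\kappa(S^*)=\bar\kappa(S^*_0)=2$.

Finally, $\mathcal U/\langle\tau^2\rangle\to S^*$ is an étale double cover, so $S^*$ is not $\mathbb Z$-acyclic.

If $q$ is Du Val, then $K+D$ is orthogonal to every component of $E$, so $\kappa(K+D)=\kappa(K+D+E)=2$. Parts 2 and 3 of Theorem A therefore follow from part 1 and [GKMR, Thm. 1].

**In §§4–9 we assume that $q$ is not Du Val, so $g\ge3$. We prove that $S\cong S^*$.**

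## 4. The volume form

By (F1) there is a unique expression $K\sim_{\mathbb Q}\sum_{C\subset\Gamma}k_CC$. Call a component $C$ *integral* if $k_C\in\mathbb Z$, and *fractional* otherwise. For $Q\subset\Gamma$, let $n_Q$ be the least common denominator of the $k_C$ with $C\subset Q$. Put $N=n_\Gamma$. On $E$ the $k_C$ are the discrepancies, which lie in $(-1,0)$. So all components of $E$ are fractional and $N\ge2$.

As $\operatorname{Pic}V$ is torsion-free, there is an $N$-canonical form with divisor $\sum Nk_CC$. Its $N$-th root $\Omega$ is a nowhere vanishing 2-form on a connected étale $\mu_N$-cover of $S_0$. The group $\mu_N$ acts on $\Omega$ by a faithful character, and the monodromy around $C$ is $e^{2\pi ik_C}$.

We use the following notation.

- $V/E$ is $V$ with $E$ contracted.
- $\hat V$ is the normalization of $V/E$ in the cover. It has quotient singularities.
- $\tilde S,\hat D\subset\hat V$ are the preimages of $S$ and $D$.
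- $\tilde V$ is the minimal resolution of $\hat V$.

Call an integral component *split* if it has no fractional neighbour.

**Lemma 4.1.**

(a) *$n_D=N$.*

(b) *The product of the monodromies around the neighbours of an integral component is 1. In particular, it cannot have exactly one fractional neighbour.*

(c) *A connected union of split components has $N$ disjoint lifts to $\hat V$ and is negative semidefinite.*

*Proof.* (a) The curve $\hat D$ is connected because $\tilde S$ is affine. So $\hat D/\mu_{n_D}$ is a connected unramified cover of the simply connected curve $D$.

(b) The component is a sphere.

(c) The cover is unramified, hence trivial, over a simply connected neighbourhood of the union. Apply the Hodge index theorem to two disjoint lifts. ∎

Let $\lambda$ be the inverse of the character of $\Omega$. A subscript $\lambda$ denotes the eigenspace in complex cohomology. Local sections of $K$ on $S_0$ have the form $f\Omega$, where $f$ has character $\lambda$. The rule $\nabla(f\Omega)=df\otimes\Omega$ defines a flat logarithmic connection on $\mathcal O(K)$, with residue $-k_C$ along $C$. Let $\mathbb L$ be its local system.

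The points over $q$ have nontrivial stabilizers, which act trivially on the rational cohomology of their links. Hence $H^i(S_0,\mathbb L)=H^i(\tilde S)_\lambda$. This vanishes for $i\ne1,2$. Since $e(S_0)=0$, we may put
$$m=\dim H^1(\tilde S)_\lambda=\dim H^2(\tilde S)_\lambda .$$
By Galois conjugation, every faithful character gives the same $m$. So $\dim H^2_c(\tilde S)_\lambda=m$ by duality. Also $\dim H^1(\hat V)_\lambda\le m$. The exact sequence
$$H^1(\hat V)\to H^1(\hat D)\to H^2_c(\tilde S)\to H^2(\hat V)\to H^2(\hat D)$$
now gives
$$\dim H^1(\hat D)_\lambda+\dim\big(H^{2,0}(\tilde V)\oplus H^{0,2}(\tilde V)\big)_\lambda\le2m.\tag{4.1}$$

Let $D^-$ be the union of the components for which $k_C$ is a negative integer, and put $U=V\setminus(\Gamma-D^-)$. A *split pole* is a connected component of $D^-$ all of whose components are split.

**Proposition 4.2.** *Either there is a split pole, or the restriction $H^1(U,\mathbb L)\to H^1(D^-\cap U,\mathbb L)$ is not injective.*

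*Proof.* By (F4) there is a spectral sequence
$$E_1^{i,j}=H^j\big(V,\Omega^i_V(\log\Gamma)\otimes K\big)\ \Longrightarrow\ \mathbb H^{i+j}=H^{i+j}(U,D^-\cap U;\mathbb L).$$
We know the following terms.

- $E_1^{0,0}=0$ and $E_1^{0,2}=\mathbb C$, since $V$ is rational.
- $E_1^{1,2}$ is dual to $H^0(T_V(-\log\Gamma))$. This vanishes, since a pair of log general type has a finite automorphism group.
- Let $P$ be the positive part of $K+\Gamma$. It is nef and big, and $\lceil P\rceil=K+\Gamma$ by (F1). Kawamata–Viehweg vanishing gives $E_1^{2,j}=H^j(2K+\Gamma)=0$ for $j>0$.

So $\mathbb H^0=\mathbb H^3=\mathbb H^4=0$. The term $E_1^{0,2}$ survives, so $\mathbb H^2\ne0$. The Euler characteristic of $\mathbb H^*$ is $e(S_0)=0$. Hence $\mathbb H^1\ne0$.

Now use the exact sequence
$$H^0(D^-\cap U,\mathbb L)\to\mathbb H^1\to H^1(U,\mathbb L)\to H^1(D^-\cap U,\mathbb L).$$
Its first term is nonzero exactly when there is a split pole. ∎

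**Lemma 4.3.** *Let $Z$ be a split pole and put $Z^+=-\sum_{C\subset Z}k_CC$. There is a nonzero $\sigma\in H^0(V,K+Z^+)$ having the same principal part along $Z$ as a branch of $\Omega$. Neither $Z$ nor a lift of $Z$ can lie in a curve that is contracted to a smooth point or to a rational singularity.*

*Proof.* A branch of $\Omega$ near $Z$ gives a nonzero section of $\omega_{Z^+}=\mathcal O(K+Z^+)|_{Z^+}$. It lifts to $\sigma$ because $H^1(V,K)=0$. By duality $H^1(\mathcal O_{Z^+})\ne0$, which gives the last assertion. ∎

## 5. An inequality for smaller boundaries

Let $\Delta\le\Gamma$ be a reduced divisor that contains all fractional components and satisfies $\kappa(K+\Delta)\ge0$. Let $\psi:(V,\Delta)\to(X,\Delta_X)$ be the contraction of $E$ followed by a run of the log minimal model program. Say that a connected component $Q$ of $\Delta$ *disappears* if $\psi(Q)$ is a point of $X\setminus\Delta_X$. Such a point is smooth or a quotient singularity. Put $w(Q)=1/n_Q$ if $Q$ disappears, and $w(Q)=0$ otherwise.

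**Lemma 5.1.** *With $Q$ running over the connected components of $\Delta-E$,*
$$0\le\tfrac13\operatorname{vol}(K+\Delta)\le e(V\setminus\Delta)+\frac1g+\sum_Qw(Q).$$
*If $Q$ disappears and is a whole fibre of $\psi$, then $w(Q)$ may be replaced by $1/|G_{\psi(Q)}|$.*

*Proof.* Let $(X_i,\Delta_i)$ be the dlt pairs in the program, starting with $X_0=V/E$. Give a point $x\in X_i\setminus\Delta_i$ the weight $1/n_x$, where $n_x$ is the order of the local monodromy group of $\mathbb L$ at $x$. As an exception, give $q$ the weight $1/g$ until a curve through it is contracted. Let $W_i$ be the weighted Euler characteristic of $X_i\setminus\Delta_i$. Then $W_0=e(V\setminus\Delta)+1/g$.

Let $C\cong\mathbb P^1$ be the curve contracted at a given step.

- *$C$ is disjoint from $\Delta_i$.* Its transform on the minimal resolution is a $(-1)$-curve. Every resolution of a quotient singularity has snc exceptional locus, so $C$ contains at most two singular points. Thus $C$ contributes to $W_i$ the sum of the weights of two points. One of them is not $q$, and its weight is at least that of the new point. So $W_{i+1}\le W_i$.
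- *$C\not\subset\Delta_i$ meets $\Delta_i$.* We have $(K_{X_i}+\Delta_i+C)\cdot C<0$, so the different on $C$ has degree less than 2. Its coefficient is at least 1 at a point of $\Delta_i$, and at least $\frac12$ at a singular point. So $C\setminus\Delta_i$ is an affine line containing at most one singular point of $X_i$, and $W_{i+1}<W_i$.
- *$C\subset\Delta_i$.* Then $W_i$ is unchanged, unless $C$ is all that remains of some $Q$. In that case it increases by at most $1/n_Q$.

Every point of $X\setminus\Delta_X$ has weight at least $1/|G_x|$. Both assertions now follow from (F2). ∎

## 6. The cover has nonzero first cohomology

**Proposition 6.1.** *$m>0$.*

*Proof.* Suppose that $m=0$. Then $H^1(U,\mathbb L)\subset H^1(S_0,\mathbb L)=0$, so there is a split pole $Z$ by Proposition 4.2.

*Step 1: the shape of $D$.* Let $\Sigma\supset Z$ be the maximal connected union of integral components. By Lemma 4.1(a), $\Sigma\ne D$. Let $\nu(C)$ be the number of fractional neighbours of $C$, and let $\Sigma^\circ$ be $\Sigma$ minus its points on fractional components.

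We have $e(\Sigma^\circ)=1+\sum_{C\subset\Sigma}(1-\nu(C))$ and $H^0_c(\Sigma^\circ,\mathbb L)=0$. The dimension of $H^2_c(\Sigma^\circ,\mathbb L)$ is the number of split components of $\Sigma$. Hence
$$\dim H^1_c(\Sigma^\circ,\mathbb L)=-1+\sum_{C\subset\Sigma,\ \nu(C)>0}(\nu(C)-1).$$
This space is a direct summand of $H^1(\hat D)_\lambda$, which vanishes by (4.1). By Lemma 4.1(b), exactly one component $B$ of $\Sigma$ is not split, and $\nu(B)=2$.

The connected components of $D-B$ are therefore:

- two branches $Q_1,Q_2$, attached to $B$ through fractional components;
- a branch $T\supset Z$ and $t\ge0$ further branches, all consisting of split components.

Put $\Delta=\Gamma-B$. Then $e(V\setminus\Delta)=-1-t$.

*Step 2: $\kappa(K+\Delta)\ge0$.* Let $Z_1,\dots,Z_N\subset\tilde V$ be the lifts of $Z$. Since $m=0$, no faithful character occurs in $H^1(\tilde V,K_{\tilde V})$. So there is a 2-form $\Omega'$ with the same character as $\Omega$, the same principal parts along the $Z_j$, and no other poles.

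Let $\sigma$ be as in Lemma 4.3. For each $j$ there is a root of unity $\zeta_j$ such that $\sigma_j=\sigma-\zeta_j\Omega'$ has poles only on the $Z_i$ with $i\ne j$. It is nonzero because $\sigma$ and $\Omega'$ have different characters.

Suppose that $\kappa(K+\Delta)=-\infty$. By (F3), $V\setminus\Delta$ is dominated by images of $\mathbb A^1$, and hence so is its étale cover. Through a very general point of $\tilde V$ we obtain a free rational curve $f:\mathbb P^1\to\tilde V$ meeting at most one $Z_j$. Then some $\sigma_j$ gives a nonzero section of $f^*K_{\tilde V}$, which has negative degree. This is a contradiction.

*Step 3: $Q_1$ and $Q_2$ contract to points with small local groups.* Apply Lemma 5.1. The branch $T$ does not disappear, by Lemma 4.3. Since $g\ge3$ and $n_{Q_i}\ge2$, the inequality forces the other $t+2$ branches to disappear. So $\Delta_X=\psi(T)$.

The divisor $E$ disappears too. Indeed, the program lifts to the cover. By the connectedness theorem [KM, Thm. 5.48], no lifted step joins two connected components of the boundary. So the $N$ lifts of $T$ have disjoint images, and the cover is unramified over $\psi(T)$. It is ramified over $\psi(E)$.

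Let $R$ be the union of the curves contracted to points of $X\setminus\Delta_X$. It contains $\Delta-T$, is negative definite, and is disjoint from $T$. By Lemma 4.1(c) and (F1), the components of $R+T$ are independent and span a negative semidefinite subspace. Their number is thus at most $\rho(V)-1$, which is the number of components of $\Delta$. Hence $R=\Delta-T$.

So $Q_1$ and $Q_2$ are whole fibres of $\psi$. Let $g_1\le g_2$ be the orders of the local groups at their images. Lemma 5.1 gives
$$\frac1g+\frac1{g_1}+\frac1{g_2}\ge1 .$$
We have $n_{Q_i}\mid g_i$. By Lemma 4.1, $\gcd(n_{Q_1},n_{Q_2})>1$ and $N=\operatorname{lcm}(n_{Q_1},n_{Q_2})$. Therefore
$$(g_1,g_2)\in\{(2,2),(2,4),(3,3),(2,6)\}.$$
In the last case $g=3$, so $3\mid N$ and $n_{Q_2}=6$. Small subgroups of $GL_2(\mathbb C)$ of these orders are cyclic.

*Step 4: Riemann–Roch.* Let $V'$ be obtained from $V$ by contracting $E$, $Q_1$ and $Q_2$. The Weil divisor $L=K_{V'}-\sum_{C\subset\Sigma}k_CC$ is numerically trivial, and $\mathcal O(L)$ is the $\lambda$-eigensheaf of the cover. Since $m=0$, inequality (4.1) gives $\chi(\mathcal O(L))=0$.

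Orbifold Riemann–Roch [Ka] reads
$$\chi(\mathcal O(L))=1+c_q+c_1+c_2,\qquad c_x=\frac1{|G_x|}\sum_{1\ne h\in G_x}\frac{\rho_x(h)-1}{\det(1-h)},$$
where $\rho_x$ is the character describing $L$ at $x$. Near $q$ we have $L\sim K_{V'}$, so $\rho_q=\det$. The substitution $h\mapsto h^{-1}$ then gives $c_q=0$.

For a cyclic group of order $n$, the Cauchy–Schwarz inequality gives
$$|c_x|\le\frac2n\sum_{\zeta^n=1,\ \zeta\ne1}\frac1{|1-\zeta|^2}=\frac{n^2-1}{6n}.$$
For $n=2,3,4$ this bound is $\frac14,\frac49,\frac58$. For $n=6$ and faithful $\rho_x$, we have instead
$$|c_x|\le\frac16\sum_{\zeta^6=1,\ \zeta\ne1}\frac1{|1-\zeta|}=\frac16\Big(2+\frac2{\sqrt3}+\frac12\Big)<\frac23 .$$
In all four cases $|c_1+c_2|<1$. This contradicts $\chi(\mathcal O(L))=0$. ∎

## 7. The Albanese map

Let $\tau$ generate $\mu_N$ and let $\Phi_N$ be the cyclotomic polynomial. Put
$$\mathcal A=\operatorname{Alb}(\tilde V)/\Phi_N(\tau)\operatorname{Alb}(\tilde V).$$
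Since $\hat V$ has rational singularities, there is an equivariant morphism $\alpha:\hat V\to\mathcal A$. The space $H^1(\mathcal A)$ is the sum of the eigenspaces of $H^1(\hat V)$ with faithful characters.

**Proposition 7.1.** *$\dim\alpha(\hat V)\le1$.*

*Proof.* Suppose not. Choose holomorphic eigenforms $\theta_1,\theta_2$ on $\mathcal A$ with $\theta_1\wedge\theta_2\ne0$ on $\tilde V$. Then $\kappa(\tilde V)\ge0$. So for every $\Delta\le\Gamma$ containing the fractional components,
$$\kappa(K+\Delta)\ge0,\qquad\operatorname{vol}(K_{\tilde V})\le N\operatorname{vol}(K+\Delta).\tag{7.1}$$

Let $B_1,\dots,B_\ell$ be the components of $D$ whose preimages are not contracted by $\alpha$. Nontrivial elements of $\mu_N$ have finitely many fixed points on $\mathcal A$, so each $B_i$ is integral. The curves over $B_i$ have positive genus, so $B_i$ has at least three fractional neighbours.

By (F1), the invariant classes in $H^2(\hat V)$ that vanish on the curves over $D-\sum B_i$ form a space $W$ of dimension $\ell$. It contains $\theta_1\wedge\bar\theta_1$ and $\theta_2\wedge\bar\theta_2$, which have nondegenerate Gram matrix. So $\ell\ge2$.

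The characters of $\theta_1$ and $\theta_2$ are not mutually inverse, since $p_g(V)=0$. If $\varphi(N)\le2$, where $\varphi$ is Euler's function, they are therefore equal. Then $W$ contains all four classes $\theta_i\wedge\bar\theta_j$, which again have nondegenerate Gram matrix. Thus
$$\varphi(N)\le2\ \Longrightarrow\ \ell\ge4.\tag{7.2}$$

Lemma 5.1 for $\Delta=\Gamma-B_i$ gives $\sum_Q(1-w(Q))\le2+\frac1g\le\frac73$, where $Q$ runs over the branches of $D$ at $B_i$. Each term is $0$ or at least $\frac12$, and branches attached through fractional components give positive terms. A branch containing another $B_j$ gives the term 1, since only rational curves lie over a quotient singularity.

So exactly three terms are positive, and they belong to the branches attached through fractional components. Exactly one of these branches does not disappear, and it contains all the other $B_j$. Let $n_i'\le n_i''$ be the numbers $n_Q$ of the other two, and put $p_i=1-1/n_i'-1/n_i''$. All further branches have $n_Q=1$. We obtain
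$$0\le\tfrac13\operatorname{vol}(K+\Gamma-B_i)\le\tfrac13-p_i.\tag{7.3}$$

Let $o_i>1$ be the order of the monodromy around the third fractional neighbour of $B_i$. By Lemma 4.1(b), the possibilities are:

| $(n_i',n_i'')$ | $(2,3)$ | $(2,4)$ | $(2,5)$ | $(2,6)$ | $(3,3)$ |
|---|---|---|---|---|---|
| $p_i$ | $1/6$ | $1/4$ | $3/10$ | $1/3$ | $1/3$ |
| $o_i$ | $6$ | $4$ | $10$ | $3$ or $6$ | $3$ |

The $B_i$ are disjoint, and one connected component of $D-\sum B_i$ meets all of them. Let $n_0$ be its number $n_Q$. Then $o_i\mid n_0$, so $1/n_0\le p_i$ for all $i$. Lemma 5.1 gives
$$0\le\tfrac13\operatorname{vol}\Big(K+\Gamma-\sum B_i\Big)\le\frac13-\sum p_i+\frac1{n_0}.\tag{7.4}$$
If $\ell\ge3$, this forces $\ell=3$, all $p_i=\frac16$ and $n_0=6$. Then $N=n_D=6$, contradicting (7.2). Hence $\ell=2$ and $\varphi(N)\ge4$.

We now exclude each value of $\kappa(\tilde V)$.

*The case $\kappa=2$.* By (7.1) and (7.3), both $p_i$ are less than $\frac13$. The table then gives $n_0=n_D=N$. By (7.1) and (7.4), $\operatorname{vol}(K_{\tilde V})\le3$. Since $h^{1,0}(\tilde V)\ge2$, this contradicts (F5).

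*The case $\kappa=1$.* The general fibres of the Iitaka fibration map onto translates of a $\tau$-invariant elliptic subgroup of $\mathcal A$. On its tangent line, $\tau$ acts by a primitive $N$-th root of unity. So $\varphi(N)\le2$, a contradiction.

*The case $\kappa=0$.* By the classification of surfaces, $\alpha$ is birational onto the abelian surface $\mathcal A$. So $\varphi(N)=4$. Let $\hat B_i$ be the preimage of $B_i$. The divisor of $\Omega$ on $\mathcal A$ is $\sum_ik_{B_i}\alpha_*\hat B_i$, and it is linearly trivial. Intersecting it with the basis $\theta_j\wedge\bar\theta_j$ of $W$ gives $k_{B_1}=k_{B_2}=0$.

Thus $\Omega$ is a constant multiple of $\theta_1\wedge\theta_2$. A product of two faithful characters is then faithful, so $N$ is odd. Hence $N=5$. But $n_1'\in\{2,3\}$ divides $N$, a contradiction. ∎

## 8. The fibration

**Proposition 8.1.** *There is an equivariant morphism $\hat f:\hat V\to\hat Y$, with connected fibres, onto a smooth projective curve on which $\mu_N$ acts faithfully. If $\tilde Y=\hat f(\tilde S)$, then $H^1(\tilde Y)_\lambda\to H^1(\tilde S)_\lambda$ is an isomorphism.*

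*Proof.* The quotient $H^1(\tilde S)/H^1(\hat V)$ is the space of numerical relations among the components of $\hat D$. Its $\lambda$-part involves only components with trivial stabilizer, that is, lifts of split components. So it vanishes unless some maximal connected union $T$ of split components has a degenerate intersection form.

Such a $T$ is negative semidefinite, so the kernel of its form is spanned by an effective divisor $T^+$ with support $T$. By the Hodge index theorem and (F1), there is at most one such $T$. Put $\varepsilon=1$ if it exists, and $\varepsilon=0$ otherwise. Then
$$0<m\le\dim H^1(\hat V)_\lambda+\varepsilon .$$

If $\mathcal A\ne0$, let $\hat f$ be the Stein factorization of $\alpha$. Its image is a curve by Proposition 7.1.

If $\mathcal A=0$, then $T$ exists. The $N$ lifts of $T^+$ are nef, disjoint and conjugate, hence numerically equivalent. Take a nonzero integral combination of them that is killed by $\Phi_N(\tau)$. It is numerically trivial. Since $\Phi_N(\tau)$ is an isogeny of $\operatorname{Pic}^0(\tilde V)$, a multiple of it is the divisor of a function. The zeros and poles of this function are disjoint, so it is a morphism to $\mathbb P^1$. Let $\hat f$ be its Stein factorization, which is equivariant because the class of a fibre is invariant.

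In both cases, if $T$ exists, its lifts are vertical and hence support $N$ distinct fibres. These lie over a free orbit in $\hat Y\setminus\tilde Y$. So
$$\dim H^1(\tilde Y)_\lambda\ge\dim H^1(\hat V)_\lambda+\varepsilon\ge m .$$
In particular the action on $\hat Y$ is faithful. Pullback on $H^1$ is injective, which finishes the proof. ∎

Let $f:V\to\hat Y/\mu_N=\mathbb P^1$ be the induced fibration. The divisor $E$ is vertical, and the horizontal components of $D$ are integral. By (F1) at most one fibre lies in $D$, so $Y=f(S)$ is $\mathbb P^1$ or $\mathbb A^1$. The maps $f$ and $\hat f$ have the same general fibre $F$. Put $F^\circ=F\setminus D$.

**Lemma 8.2.**

(a) *Split poles are vertical.*

(b) *If there is no split pole, then $k_H\ge0$ for every horizontal component $H\subset D$.*

(c) *$F$ has positive genus.*

*Proof.* (a) A lift of a split horizontal component is a rational curve dominating $\hat Y$. Then $\mathcal A=0$, so $T$ exists. The component meets $T$ and so belongs to $T$ by maximality. But $T$ is vertical.

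(b) Suppose that $k_H<0$, so that $H\subset D^-$. Every nonzero class in $H^1(U,\mathbb L)\subset H^1(S_0,\mathbb L)$ comes from $\tilde Y$. It stays nonzero over any dense Zariski open subset of $\tilde Y$, and on any finite cover of that subset. So it is nonzero on $H\cap U$. This contradicts Proposition 4.2.

(c) Otherwise $K\cdot F=-2$, so some horizontal $H$ has $k_H<0$. By (a) and (b) there is a vertical split pole $Z$. Then $(K+Z^+)\cdot F<0$, contradicting Lemma 4.3. ∎

We now derive a version of Suzuki's formula. Over $Y$, contract $E$ and the vertical part of $D$ by Grauert's criterion. This gives a normal analytic surface $\mathcal X=S\sqcup\mathcal H$, proper over $Y$, with $\mathcal H$ finite over $Y$. Define $\tilde{\mathcal X}=\tilde S\sqcup\tilde{\mathcal H}\to\tilde Y$ in the same way.

Let $r_s$ be the ramification index of $\tilde Y\to Y$ over $s$. It divides every multiplicity in the fibre $\mathcal X_s$, because the cover is étale over $S_0$.

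Call $x\in S$ *bad* if the reduced fibre through $x$ is singular at $x$. At $q$ this is to be tested on the chart $\mathbb C^2$. Call a point *special* if it is bad or lies on $\mathcal H$. For a special point $x$, let $M_x$ be the Milnor fibre of $f$ at $x$, with the points of $\mathcal H$ removed.

By normality, the monodromy permutes the connected components of $M_x$ transitively. So if $\mathcal H$ has $b_x\ge1$ branches at $x$, every component has at least $b_x$ punctures. If the components have genus $\gamma_x$, then
$$-e(M_x)\ge2\gamma_x+b_x-1\ge0.\tag{8.1}$$
At a bad point we also have $e(M_x)\le0$. Indeed, a plane curve germ whose Milnor fibre is a union of discs is a power of a smooth germ.

Let $A$ run over the connected components of the fibres minus their special points, and let $\mu_A$ be the multiplicity of $A$. Let $e_o$ denote the Euler characteristic in which $q$ counts as $1/g$. By (F1), $e(A)\le0$. For each $s\in Y$,
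$$e(F^\circ)=\sum_{A\subset\mathcal X_s}\mu_A\,e_o(A)+\sum_{x\in\mathcal X_s\text{ special}}e(M_x).\tag{8.2}$$
We also have
$$\frac1g=e_o(S)=\frac{e(\tilde Y)}N\,e(F^\circ)+\sum_s\Big(e_o(S\cap\mathcal X_s)-\frac{e(F^\circ)}{r_s}\Big).$$
Substituting (8.2) gives
$$\frac1g=\frac{e(\tilde Y)}N\,e(F^\circ)+\sum_{x\text{ bad}}e_o(x)+\sum_A\Big(\frac{\mu_A}{r_{f(A)}}-1\Big)\big(-e_o(A)\big)+\sum_{x\text{ special}}\frac{-e(M_x)}{r_{f(x)}}.\tag{8.3}$$
Every term is nonnegative, since $H^1(\tilde Y)\ne0$ and $e(F^\circ)<0$.

If $q$ is bad, all terms of (8.3) other than $e_o(q)$ vanish.

Suppose that $q$ is not bad, and let $q\in A$. On the chart, $f-f(q)$ is the $\mu_A$-th power of a coordinate. The local group contains no pseudo-reflections, so it acts faithfully on this coordinate, and $g\mid\mu_A$. Moreover $-e_o(A)\ge1-\frac1g>\frac1g$, so (8.3) forces $\mu_A=r_{f(q)}$. From (8.2) and (8.3) we obtain
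$$g\mid r_{f(q)},\qquad-e(F^\circ)\ge g-1,\qquad-\frac{e(\tilde Y)}N\le\frac1{g(g-1)}\le\frac16.\tag{8.4}$$

## 9. End of the proof of Theorem A

### 9.1. The base is not complete

Suppose that $Y=\mathbb P^1$. The class of $F$ and the vertical components of $\Gamma$ are then independent and orthogonal to $F$. By (F1), $D$ has at least two horizontal components. The preimage of each one dominates $\hat Y$, so $\dim H^1(\hat D)_\lambda\ge2m$. By (4.1), the form $\Omega$ is not holomorphic on $\tilde V$. We show that it is.

The curve $\mathcal H$ is connected and reducible, so some $b_x\ge2$. Hence the last sum in (8.3) is positive, and $q$ is not bad.

If $\hat Y$ had genus $\gamma\ge2$, Wiman's bound $N\le4\gamma+2$ would give $-e(\hat Y)/N\ge\frac15$, contradicting (8.4). So $\hat Y$ is elliptic and all $r_s\le6$. Then (8.3) gives $\sum_x-e(M_x)\le2$. Since some $b_x\ge2$, inequality (8.1) shows that $\gamma_x=0$ for all $x\in\mathcal H$. Thus the Milnor fibres of $\tilde{\mathcal X}\to\tilde Y$ at the points of $\tilde{\mathcal H}$ have genus zero.

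A normal surface germ carrying a function with Milnor fibre of genus zero is rational. Indeed, by semistable reduction, a finite cover of the germ has a resolution on which a root of the function has a reduced normal crossing divisor. Genus zero forces the exceptional curve to be a tree of rational curves. Its fundamental cycle is reduced, so Artin's criterion applies. Rationality descends under finite covers.

So $\tilde{\mathcal X}$ has rational singularities. By Lemmas 4.3 and 8.2(a), there is no split pole. By Lemma 8.2(b), $\Omega$ is holomorphic on the smooth locus of $\tilde{\mathcal X}$, and hence on every resolution. This is the desired contradiction.

### 9.2. The affine base

Now $Y=\mathbb A^1$. Then $N$ is the least common multiple of the $r_s$. Since $H^1(\tilde Y)\ne0$, at least two of the $r_s$ exceed 1. We have $e(\tilde Y)/N=1-\sum(1-1/r_s)$. So (8.3) and (8.4) leave two cases.

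- **(I)** The point $q$ is bad, the nontrivial indices $r_s$ are $(2,2)$, and $N=2$.
- **(II)** The point $q$ is not bad, $g=3$, the nontrivial indices are $(2,3)$, $N=6$ and $e(F^\circ)=-2$.

In both cases the last two sums in (8.3) vanish, and no point other than $q$ is bad. In particular, for $x\in\mathcal H$ the surface $M_x$ is a union of once-punctured discs.

No $A$ has $e_o(A)=0$. Such an $A$ would be isomorphic to $\mathbb C^*$, with both ends on $\mathcal H$ by (F1). The nearby fibre would then contain a sphere, contradicting Lemma 8.2(c).

Hence $\mu_A=r_{f(A)}$ for all $A$, and $\tilde{\mathcal X}\to\tilde Y$ has reduced fibres. By (F6), this map is smooth along $\tilde{\mathcal H}$, and $\tilde{\mathcal H}\to\tilde Y$ is étale. In case (II) the map is smooth everywhere. In case (I) it has exactly one critical point, which lies over $q$ and is a node of its fibre. That fibre is a stable curve when marked by $\tilde{\mathcal H}$, because all $e(A)<0$.

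**Case (I) is impossible.** Here $\tilde Y=\mathbb C^*$, the involution is $t\mapsto1/t$, and we may assume that the node lies over $t=1$.

Let $T_0,T_1,T_\infty$ be the monodromies on $H^1(F)$, with $T_0T_1T_\infty=1$. By the Picard–Lefschetz formula, $T_1x=x+c\langle x,v\rangle v$ with $c\ne0$. The involution shows that $T_0$ and $T_\infty$ are conjugate. They are symplectic, so $T_0$ and $T_0T_1=T_\infty^{-1}$ have the same characteristic polynomial. As in the theory of hypergeometric groups [BH], we use the identity
$$\det(1-zT_0T_1)=\det(1-zT_0)\Big(1-c\sum_{j\ge1}\langle T_0^jv,v\rangle z^j\Big).$$
It shows that $\langle T_0^jv,v\rangle=0$ for all $j\ge0$. So the span of the $T_0^jv$ is invariant under the monodromy group, and $T_1$ acts trivially on it and on the quotient. By Deligne's semisimplicity theorem, $T_1=1$.

The period map therefore lifts to a holomorphic map from $\mathbb C\setminus2\pi i\mathbb Z$ to a bounded domain, so it is constant. Thus the smooth fibres have a constant polarized Jacobian $J$, and $T_0$ has finite order.

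After a base change $t=s^n$, the relative Jacobian is a product and $\tilde{\mathcal H}$ splits into sections. Embed the smooth fibres in $J$ using one section. By Torelli's theorem their images are translates of a fixed curve, up to sign. Every map from a rational curve to $J$ is constant, so the images and the marked points are constant. The moduli map of our family of stable pointed curves is then constant. This contradicts the presence of a nodal fibre.

**Case (II) gives $S^*$.** Here $\hat Y\to\mathbb P^1$ is the cyclic cover with indices $(2,3,6)$. So $\tilde Y=\mathcal E\setminus\{0\}$ with the linear action of $\mu_6$. By Lemma 8.2(c), the fibres are curves of genus one with two marked points.

The stabilizers of points of $\tilde S$ have order 1 or 3. So on the fibre over a point of order 2, the involution has at most two fixed points. It is therefore a translation, and it exchanges the marked points. In particular it acts trivially on $H^1$ of that fibre.

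The monodromy representation of the orbifold group $\mathbb Z/2*\mathbb Z/3$ thus factors through $\mathbb Z/3$, so it is trivial on $\pi_1(\tilde Y)$. The period map is constant, and the relative Jacobian is a product $\tilde Y\times J$.

Define $\delta:\tilde{\mathcal H}\to J\setminus\{0\}$ by sending a marked point to its difference with the other marked point. On the fibres just considered, its values have order 2. On a fibre through a point over $q$, an automorphism of order 3 fixes both marked points, so its values have order 3. Hence $\delta$ is nonconstant on each component of $\tilde{\mathcal H}$.

The double cover $\tilde{\mathcal H}\to\mathcal E\setminus\{0\}$ extends to an étale cover of $\mathcal E$, because the loop around $0$ is a commutator. If this cover were connected, its deck transformation would be a translation changing the sign of the nonconstant affine map $\delta$. This is impossible, so $\tilde{\mathcal H}$ consists of two sections.

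On either section, $\delta$ extends to an étale map $\mathcal E\to J$ with at most one point over $0$. So it is an isomorphism fixing $0$. Consequently
$$\tilde S\cong\{(x,y)\in\mathcal E^2:\ x\ne0,\ y\ne0,\ y\ne x\}.$$

The generator of $\mu_6$ lying over $x\mapsto-\omega x$ extends to an affine automorphism of $\mathcal E^2$ preserving $\{y=0\}\cup\{y=x\}$. If it preserved both curves, it would be the scalar $-\omega$, whose cube has fixed points on $\tilde S$. So it exchanges them, and equals $(x,y)\mapsto(-\omega x,\ \omega(y-x))$.

In the coordinates $u=y$ and $v=y-x$, we get $\tilde S=\mathcal U$, and the generator is $(u,v)\mapsto(\omega v,\omega u)$. Hence $S\cong S^*$. Together with §3, this proves Theorem A. ∎

## 10. Proof of Theorem B

Let $J$ be the Jacobian of the curve $y^2=x^5+1$, and let $\zeta$ be the automorphism of order 5 induced by $x\mapsto e^{2\pi i/5}x$. Let $\Theta\subset J$ be the curve, embedded using its point at infinity.

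The fixed points of $\zeta$ are the five multiples of the point $t=(0,1)\in\Theta$, and each has type $\frac15(1,2)$. The curve $\Theta$ contains $0$ and $\pm t$. Since $1+\zeta$ is a unit of $\mathbb Z[\zeta]$, the curve $\Theta'=(1+\zeta)\Theta$ is smooth and invariant. It contains $0$ and $\pm2t$. We have $\Theta^2=\Theta'^2=2$ and
$$\Theta\cdot\Theta'=\tfrac12\operatorname{Tr}_{\mathbb Q(\zeta)/\mathbb Q}\big((1+\zeta)(1+\bar\zeta)\big)=3 .$$

In the eigencoordinates $z_1=\int dx/y$ and $z_2=\int x\,dx/y$, both curves have the form $z_1=O(z_2^3)$ near $0$. Their local intersection number there is at least 3, so they meet only at $0$.

The complement $J^\circ=J\setminus(\Theta\cup\Theta')$ is affine, $e(J^\circ)=5$, and $\zeta$ acts freely on it. The two curves are numerically independent, so $H^1(J^\circ,\mathbb Q)=H^1(J,\mathbb Q)$, which has no invariants. Hence $J^\circ/\langle\zeta\rangle$ is a smooth $\mathbb Q$-homology plane.

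Let $V$ be the minimal resolution of $J/\langle\zeta\rangle$. It has five exceptional chains $A_i+B_i$, with $A_i^2=-2$ and $B_i^2=-3$, and
$$K_V\sim_{\mathbb Q}-\sum_{i=1}^5\big(\tfrac15A_i+\tfrac25B_i\big).$$
The boundary $D$ consists of these chains and the transforms $C,C'$ of $\Theta,\Theta'$. A smooth invariant curve is a coordinate axis in suitable linearizing coordinates. So each of $C,C'$ is a smooth rational curve meeting three of the chains, once each and transversally. The integer $C\cdot C'$ lies in $[0,\frac35]$, so it is zero. Thus $D$ is snc.

By the displayed formula, $K_V+\frac12D$ is $\mathbb Q$-linearly equivalent to an effective divisor with support $D$. Since $V\setminus D$ is affine, it is big.

Finally, $K_V\cdot C$ and $K_V\cdot C'$ are integers in $[-\frac65,-\frac35]$, so both equal $-1$. We get $K_V^2=-2$ and $K_V\cdot D=5-2=3$. Hence $K_V\cdot(K_V+D)=1$. ∎
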